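\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\db}{\bar\partial_b}
\newcommand{\Lb}{\bar L}
\newcommand{\eps}{\epsilon}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\hW}{\hat W}
\newcommand{\hg}{\hat\gamma}
\newcommand{\hl}{\hat\lambda}
\newcommand{\hQ}{\widehat Q}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Endpoint Estimates for the Kohn Laplacian on\\ CR Manifolds with Diagonalizable Levi Form}
\author{Claude}
\date{Autonomous unpublished manuscript}

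\begin{document}
\maketitle

\begin{abstract}
We prove endpoint $L^p$-Sobolev and H\"older estimates for the Kohn Laplacian on compact pseudoconvex CR manifolds of finite type with locally diagonalizable Levi form. This removes the loss of derivatives from the theorem of Fefferman, Kohn, and Machedon, and gives an $L^p$ theory beyond the decoupled models of Nagel and Stein. Maximal estimates fail in this setting, and the inverse is treated as a two-parameter singular integral.
\end{abstract}

\section{Introduction}
Let $M$ be a compact pseudoconvex CR manifold of hypersurface type, equipped with a Hermitian metric and a smooth volume form, and let
$$\Box_b=\db\db^*+\db^*\db$$
be its Kohn Laplacian. When the Levi form is definite, the relative inverse of $\Box_b$ is governed by one-parameter Calder\'on-Zygmund theory \cite{FS74,RS76}. There is a similar theory for manifolds of finite type in dimension three \cite{Chr88,FK88}, and in higher dimensions when the eigenvalues of the Levi form are comparable \cite{Koe02}. If they are not comparable, maximal estimates fail \cite{Der78} and singularities of product type appear \cite{Mac88}.

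Two results go past this obstruction. Fefferman, Kohn, and Machedon \cite{FKM90} assume that the Levi form is locally diagonalizable and of finite type $m$. They show that the inverse of $\Box_b$ gains $\frac2m-\eps$ derivatives in H\"older spaces, for every $\eps>0$. Nagel and Stein \cite{NS06} obtain sharp $L^p$ and H\"older estimates on the decoupled polynomial models
$$\operatorname{Im}z_{n+1}=P_1(z_1)+\cdots+P_n(z_n).$$
Their proof descends from a product of three-dimensional manifolds, and so depends on the exact splitting of the model. For domains with diagonalizable Levi form, the Bergman and Szeg\H{o} projections on functions were later treated by Charpentier and Dupain \cite{CD06a,CD06b}.

The purpose of this paper is to prove the endpoint estimates for every compact manifold in the class of \cite{FKM90} of dimension at least five. The inverse of $\Box_b$ gains exactly $\frac2m$ derivatives, both in H\"older spaces and in $L^p$-Sobolev spaces ($1<p<\infty$). The Hodge projections in every degree, and the natural Riesz transforms, are bounded on $L^p$. The manifold need not be given as a hypersurface, and the metric is arbitrary.

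Our starting point is Street's work on two-sided convolution operators \cite{Str08}. There, an operator is a sum over two scales of elementary pieces, and the pieces are dominated by a composition of one-parameter maximal functions. Street suggested that such a structure should be sought in problems like that of \cite{NS06}. We find it here. One scale is the wavelength $\delta$ in the direction transverse to the complex tangent space. The other is the parameter $t$ in the resolvent $(1+t^2\Box_b)^{-1}$.

Several other ideas are borrowed. The balls of Section \ref{SecBalls} go back to \cite{FKM90,CD06a}, and are rescaled as in \cite{NSW85,Str11}. We give a direct proof of their properties, with a power saving that we need. Weights are handled by a change of Hilbert space, as in \cite{BC00}. We differentiate along vector fields that almost commute with $\db$, in the spirit of \cite{BS91}. We also use an uncertainty principle of Fefferman-Phong type \cite{Fef83}, and Lerner's stopping time \cite{Ler10}.

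\section{Statement of Results}
Throughout, $\dim M=2n+1$ with $n\ge2$, and $m\geq2$ is an integer.

\begin{defn}\label{DefnDiag}
We say that $M$ is \emph{diagonalizable of type at most $m$} if every point has a neighborhood $U$ carrying a smooth frame $L_1,\ldots,L_n$ of $T^{1,0}M$, and a real vector field $T$ transverse to $T^{1,0}M\oplus T^{0,1}M$, such that:
\begin{enumerate}
\item Modulo $T^{1,0}M\oplus T^{0,1}M$, we have $[L_j,\Lb_k]\equiv0$ for $j\ne k$, and $[L_j,\Lb_j]\equiv-i\lambda_jT$ with $\lambda_j\ge0$.
\item For each $j$ and each $x\in U$, some product of at most $m-2$ of the fields $L_j,\Lb_j$, applied to $\lambda_j$, is nonzero at $x$.
\end{enumerate}
\end{defn}

We assume this from now on. The frame need not be orthonormal. The first condition holds on locally decoupled pseudoconvex hypersurfaces, and whenever the Levi form is semidefinite with at most one zero eigenvalue.

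We work with $(0,q)$-forms of all degrees at once. Set
$$D=\db+\db^*,\qquad D^2=\Box_b.$$
The operator $D$ is essentially self-adjoint on smooth forms. Let $\Pi$ be the orthogonal projection onto its kernel; on functions, this is the Szeg\H{o} projection. We will see that $D$ has closed range, so there is a bounded operator $G$ with
$$DG=I-\Pi,\qquad G\Pi=\Pi G=0.$$
Thus $G^2$ is the relative inverse of $\Box_b$. If $f$ is in the range of $\db$, then $Gf$ is the solution of $\db u=f$ of least norm. Write $L^p_s$ for the Bessel potential spaces, and $\Lambda_s=B^s_{\infty,\infty}$ for the H\"older-Zygmund spaces.

\begin{thm}\label{ThmGain}
For $s\in\R$ and $1<p<\infty$,
$$G:L^p_s\to L^p_{s+\frac1m},\qquad G:\Lambda_s\to\Lambda_{s+\frac1m}.$$
Consequently, the relative inverse of $\Box_b$ maps $L^p_s$ to $L^p_{s+\frac2m}$ and $\Lambda_s$ to $\Lambda_{s+\frac2m}$.
\end{thm}

Let $\bar\omega^1,\ldots,\bar\omega^n$ be dual to $\Lb_1,\ldots,\Lb_n$, let $e_j=\bar\omega^j\wedge$, and let $\iota_j$ be the adjoint of $e_j$. On $U$,
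\begin{equation}\label{EqnD}
\db=\sum_je_j\Lb_j+Z,\qquad \db^*=-\sum_j\iota_jL_j+Z',
\end{equation}
where $Z,Z'$ are smooth matrices. Vector fields act on the coefficients of a form in a local basis; changing the basis only adds terms of order zero. The next theorem says that each term of \eqref{EqnD} is separately controlled by $D$.

\begin{thm}\label{ThmRiesz}
Let $\chi\in C_0^\infty(U)$, $s\in\R$, and $1<p<\infty$. The operators
$$\chi e_j\Lb_jG,\qquad \chi\iota_jL_jG$$
are bounded on $L^p_s$. Hence the Hodge projections $\db G$, $\db^*G$, and $\Pi$ are bounded on $L^p_s$, and for smooth $u$,
$$\|\db\db^*u\|_{L^p_s}+\|\db^*\db u\|_{L^p_s}\lesssim\|\Box_bu\|_{L^p_s}.$$
\end{thm}

\begin{rmk}
The gain $\frac1m$ cannot be improved. For $m$ even, consider
$$|w|^2+|z_1|^2+\cdots+|z_{n-1}|^2+|z_n|^m=1$$
with the induced metric. Rotating $z_n$ shows that $u_k=\bar z_nw^k$ is orthogonal to the CR functions, so $u_k=G\db u_k$. For $1<p\le\infty$ we have $\|u_k\|_p\approx k^{-1/m}\|w^k\|_p$ and $\|\db u_k\|_p\lesssim\|w^k\|_p$, while $u_k$ oscillates with frequency $k$.
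\end{rmk}

\noindent The proof has four steps:
\begin{enumerate}
\item We construct a two-parameter family of balls (Section \ref{SectionGeom}).
\item At frequency $1/\delta$, the resolvent of $D$ is bounded for weights adapted to these balls (Section \ref{SecBasic}).
\item Each resolvent gains one derivative at the scale of the balls (Section \ref{SecElem}).
\item The resulting elementary operators can be summed on $L^p$ (Section \ref{SecLp}).
\end{enumerate}

We fix the following conventions. The notation $A\lesssim B$ allows a constant that may depend on the orders of derivatives and weights involved, but not on points or scales; $A\approx B$ means $A\lesssim B\lesssim A$. The parameter $\delta$ is always sufficiently small. Local arguments take place in a fixed compact subset of a set $U$ as in Definition \ref{DefnDiag}, which we enlarge slightly when needed. We may assume that $U$ is a coordinate patch in which $T$ is a coordinate vector field.

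\section{A Two-Parameter Family of Balls}\label{SectionGeom}\label{SecBalls}
Write $L_j=W_{j,1}+iW_{j,2}$ with real $W_{j,1},W_{j,2}$, and put $W_0=T$. We index these $2n+1$ fields by letters $a,b,c$. The letters $(j,1),(j,2)$ have \emph{color} $j$, and the letter $0$ has color $0$. Given radii $r=(r_0,\ldots,r_n)$, we write $r_a$ for the radius of the color of $a$. For a word $I$, the symbols $W^I$ and $r^I$ denote the corresponding products. Define
$$[W_a,W_b]=\sum_c\gamma_{ab}^cW_c.$$
The coefficients with $c=0$ and $a,b\ne0$ equal $0$ or $\pm\lambda_j/2$. We call all the others \emph{ordinary}.

For $w\in\R^2$ and $j\geq1$, let $W_j^w=w_1W_{j,1}+w_2W_{j,2}$, and set
$$\Theta_j(x,\eps)=\sum_{i=0}^{m-2}\eps^{i+2}\max_{|w|=1}\big|(W_j^w)^i\lambda_j(x)\big|.$$
Define $\eps_j=\eps_j(x,\delta)$ by $\Theta_j(x,\eps_j)=\delta$, with $\eps_j=\infty$ if there is no solution, and put $\eps_0=\delta$. For $R\ge1$,
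\begin{equation}\label{EqnGrowth}
R^{1/m}\eps_j(x,\delta)\le\eps_j(x,R\delta)\le R\,\eps_j(x,\delta).
\end{equation}

\begin{prop}\label{PropGeom}
Let $\nu=\frac1{2m+1}$. There is a $\delta_0>0$ such that for $\delta\le\delta_0$ and $j\geq1$ we have $\delta^{1/2}\lesssim\eps_j\lesssim\delta^{1/m}$. Moreover, for every word $I$ and every ordinary coefficient,
\begin{equation}\label{EqnJets}
\eps^I|W^I\lambda_j|\lesssim\frac{\delta}{\eps_j^2},\qquad
\eps^I|W^I\gamma_{ab}^c|\lesssim\delta^\nu\frac{\eps_c}{\eps_a\eps_b}.
\end{equation}
\end{prop}

The proof is in Section \ref{SecProofGeom}; we first draw the consequences. For $t\ge\delta$, define
$$r_j=r_j(x;\delta,t)=\min\{t,\eps_j(x,\delta)\}.$$
Then $r_j\geq\delta$, and for ordinary coefficients,
\begin{equation}\label{EqnJetsCap}
r^I|W^I\gamma_{ab}^c|\lesssim\delta^\nu\frac{r_c}{r_a\eps_b}.
\end{equation}
Indeed, this follows from \eqref{EqnJets} if $r_c=\eps_c$. Otherwise $r_c=t\ge r_a$, and we use $\eps_b\lesssim\delta^\nu$.

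Order the letters once and for all, and define
$$\Phi_x(y)=\Big(\prod_ae^{y_aW_a}\Big)x,\qquad B(x,r)=\Phi_x\{y:|y_a|<r_a\text{ for all }a\}.$$
The maps $\Phi_x$ are uniformly smooth charts on a fixed neighborhood of $0$, so $|B(x,r)|\approx\prod_ar_a$.

\begin{cor}\label{CorChart}
There are $0<\sigma<\sigma_0$ such that, with $r=r(x;\delta,t)$ and $\eps=\eps(x,\delta)$:
\begin{enumerate}
\item[(a)] On $B(x,\sigma_0r)$, in the coordinates $y_a/r_a$, the coefficient matrix of the fields $r_aW_a$ and its inverse are bounded in every $C^k$.
\item[(b)] On $B(x,\sigma_0\eps)$ we have $\eps_j(\cdot,\delta)\approx\eps_j(x,\delta)$.
\item[(c)] Let $E\subset B(x,\sigma\eps)$ be a rectangle in the chart $\Phi_x$, with half-sides at most $\sigma r_a$. Then $E\subset B(z,\sigma_0r(z;\delta,t))$ for every $z\in E$. On $E$, each $r^\alpha\partial_y^\alpha$ is a combination of the $r^IW^I$, $|I|\le|\alpha|$, with bounded coefficients.
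\end{enumerate}
\end{cor}
\begin{proof}
Write $\partial_{y_a}=\sum_b\mathsf M_{ab}(y)W_b$, so that $\mathsf M(0)=I$. The Taylor series of $f\circ\Phi_x$ has coefficients $W^If(x)/\alpha!$, where $I$ runs over ordered words. The push-forward of a field by $e^{yW}$ has Taylor series $e^{-y\operatorname{ad}W}$ applied to that field. It follows that the Taylor coefficients of $\mathsf M$ are universal polynomials in the $W^I\gamma(x)$.

Apply this to the frame $r_aW_a$. By \eqref{EqnJets} and \eqref{EqnJetsCap}, the rescaled matrix $r_ar_b^{-1}\mathsf M_{ab}(ry)$ has bounded Taylor coefficients. Its derivatives of order at least $m$ are bounded on the unit cube, because $\delta\le r_a\lesssim\delta^{1/m}$. This gives (a). Likewise, \eqref{EqnJets} and Taylor's theorem give $\delta/2\le\Theta_j(z,\eps_j(x,\delta))\le2\delta$ for $z\in B(x,\sigma_0\eps)$, which is (b).

By (a) with $t=\infty$, and the smoothness of $\mathsf M$, on $B(x,\sigma_0\eps)$ we have
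$$|r^\alpha\partial_y^\alpha\mathsf M_{ab}|\lesssim\min\{1,\eps_b/\eps_a\}\le r_b/r_a.$$
This gives the statement about derivatives in (c). It also shows that a segment in $E$ has velocity $\sum\theta_br_bW_b$ with $|\theta|\lesssim\sigma$. The inclusion follows from (a) and (b), applied at $z$.
\end{proof}

By (a) and (b), the balls $B(x,\sigma\eps(x,\delta))$ have the usual engulfing property. They, or any fixed contractions of them, therefore contain covers of bounded overlap.

\subsection{The Maximal Function and the Weights}
Define
$$\sM f(x)=\|f\|_{L^1(M)}+\sup_r\frac1{|B(x,r)|}\int_{B(x,r)}|f|,\qquad \sM_2f=(\sM|f|^2)^{1/2}.$$
The supremum is over all radii below a small constant, and is omitted for $x$ outside our compact subset of $U$. Integrating in one $y_a$ at a time, we bound it by a composition of the one-dimensional maximal functions along the flows of the $W_a$. Each flow can be straightened. Thus, by the Fefferman-Stein inequality \cite{FS71},
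\begin{equation}\label{EqnFS}
\sM\text{ is bounded on }L^p(\ell^q)\text{ for }1<p,q<\infty.
\end{equation}

\begin{lemma}\label{LemmaWeight}
Given $x_0$ and $t\ge\delta$, there is a smooth function $\varrho$ on $M$, with $1\le\varrho\lesssim\delta^{-1}$, such that:
\begin{enumerate}
\item[(a)] $|\nabla\varrho|\lesssim\delta^{-1}$, and $r(x;\delta,t)^I|W^I\varrho(x)|\lesssim\varrho(x)^{1-1/m}$ for $|I|\ge1$.
\item[(b)] $\varrho(x)^{-1}\lesssim\eps_j(x,\delta)/\eps_j(x_0,\delta)\lesssim\varrho(x)$.
\item[(c)] $\varrho\approx1$ on $B=B(x_0,\sigma_0r(x_0;\delta,t))$, and $\int\varrho^{-N}|f|\lesssim|B|\,\sM f(x_0)$ for $N\ge2n+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $R=1,2,4,\ldots$ with $R\delta\le\delta_0$, put $r(R)=r(x_0;R\delta,Rt)$ and $B_R=B(x_0,\sigma_0r(R))$. Choose $0\leq\chi_R\leq1$ supported in $B_R$, equal to $1$ on $B(x_0,\sigma_0r(R)/2)$, and uniformly smooth in the coordinates of Corollary \ref{CorChart}(a). Set
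$$\varrho=1+\sum_RR(1-\chi_R).$$
Outside the largest ball, $\varrho$ is a constant comparable to $\delta^{-1}$, and (a) and (b) are clear. Otherwise, let $R$ be least with $x\in B_R$. By \eqref{EqnGrowth}, $\varrho(x)\approx R$, and only boundedly many terms, all with index comparable to $R$, are nonconstant near $x$. Hence $|W^I\varrho(x)|\lesssim R/r(R)^I$. Now (a) and (b) follow from
$$r_a(R)\ge R\delta,\qquad r_a(x;\delta,t)\lesssim R^{-1/m}r_a(R),\qquad \eps_j(x,R\delta)\approx\eps_j(x_0,R\delta).$$
For (c), use $|B_R|\lesssim R^{2n+1}|B|$ and $|B|\gtrsim\delta^{2n+1}$.
\end{proof}

\subsection{Proof of Proposition \ref{PropGeom}}\label{SecProofGeom}
We use two consequences of the Jacobi identity. For $k\ne j$, let $\beta=\beta_{jk}$ be the coefficient of $\Lb_k$ in $[L_j,\Lb_j]$. The coefficient of $L_k$ is then $-\bar\beta$. The $T$ component of the Jacobi identity for $L_j,\Lb_j,L_k$ reads
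\begin{equation}\label{EqnJac1}
L_k\lambda_j=\alpha\lambda_j-\beta\lambda_k,
\end{equation}
with $\alpha$ smooth. If $a,b,c$ have distinct nonzero colors $j,k,l$, the same computation for three fields of these colors gives
\begin{equation}\label{EqnJac2}
\gamma_{ab}^c\lambda_l=\alpha'\lambda_j+\alpha''\lambda_k,
\end{equation}
with $\alpha',\alpha''$ smooth.

Choose $C_1\ge1$ with $\Theta_j(x,\eps)\le C_1\eps^2$ for $\eps\le1$. This gives $\eps_j\gtrsim\delta^{1/2}$. Fix $x$ and a small $\eta>0$. For $\delta\le\delta_1=C_1\eta^2$, put
$$h=\min\{\eta,\delta^{2\nu}\},\qquad r_0=\delta,\qquad r_j=\min\{h,\eps_j(x,\delta)\},$$
so that $\delta\le r_a\le h$. Rescale by setting
$$\hW_a=r_aW_a,\qquad \hg_{ab}^c=\frac{r_ar_b}{r_c}\gamma_{ab}^c,\qquad \hl_j=\frac{r_j^2}{\delta}\lambda_j.$$
Let $N_0=4m+2$, so that $h^{N_0}\le\delta^4$, and define
$$[f]=\max_{|I|\le N_0}|\hW^If(x)|.$$
A word of length greater than $N_0$, applied to $\hg$ or $\hl_j$, gives $O(\delta^3)$.

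\begin{lemma}\label{LemmaBoot}
There is a $C_0$ such that the following holds for every $K$, once $\eta$ is small enough. Suppose that $[\hg]\le K$ for all ordinary coefficients, and $[\hl_j]\le K$ for all $j$. Then
$$[\hg]\le C_Kh^{1/2},\qquad[\hl_j]\le C_0+C_Kh^{1/2},$$
where $C_K$ does not depend on $\eta$, $\delta$, or $x$.
\end{lemma}

Let us first deduce the proposition. When $\delta=\delta_1$, we have $r_j=\eta$ for all $j\geq1$. After enlarging $C_0$, all the brackets $[\hg]$, $[\hl_j]$ are then at most $C_0$. Take $K=2(C_0+1)$, and take $\eta$ so small that $C_K\eta^{1/2}\le1$. Replacing $\delta$ by a number in $[\delta/2,\delta]$ shrinks each radius by a factor of at most $2$, and so at most doubles each bracket. By induction, the conclusion of the lemma holds for all $\delta\le\delta_1$.

In particular $r_j^{|I|+2}|W^I\lambda_j(x)|\lesssim\delta$ for words of color $j$. The finite type condition now gives $r_j\lesssim\delta^{1/m}$. Since $2\nu<1/m$, for small $\delta$ we have $h=\delta^{2\nu}$ and $r_j=\eps_j$. This proves the proposition.

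\begin{proof}[Proof of Lemma \ref{LemmaBoot}]
Constants may depend on $K$ until the final step. Let $B=B(x,\sigma_Kr)$, with $\sigma_K$ small. In the coordinates $y_a/r_a$, each $f=\hg$ or $\hl_j$ is a polynomial of degree at most $N_0$, up to an error $O(\delta^3)$. Its coefficients are given by ordered words, and the hypothesis allows us to reorder words at bounded cost. Hence
\begin{equation}\label{EqnSupJet}
\sup_B|f|\lesssim[f]+\delta^3,\qquad [f]\lesssim\sup_B|f|+\delta^3.
\end{equation}
If $r_l<h$ and $l\geq1$, then $r_l=\eps_l$. Taylor's theorem then gives, for $\sigma_K$ small,
\begin{equation}\label{EqnNondeg}
\sup_B\hl_l\gtrsim1,\qquad \Theta_l(z,r_l)\ge\delta/2\quad\text{for }z\in B.
\end{equation}

If $r_c\ge\min\{r_a,r_b\}$, then $[\hg_{ab}^c]\lesssim h$. This covers every ordinary coefficient with a letter $0$, and every one in which $c$ has the color of $a$ or $b$. Two cases remain.

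\emph{Three distinct colors $j,k,l$, with $r_l<\min\{r_j,r_k\}$.} By \eqref{EqnJac2},
$$\hg_{ab}^c\hl_l=\frac{r_kr_l}{r_j}\alpha'\hl_j+\frac{r_jr_l}{r_k}\alpha''\hl_k=O(h)\quad\text{on }B.$$
Polynomials of bounded degree on a cube satisfy $\sup|p|\sup|q|\lesssim\sup|pq|$. With \eqref{EqnSupJet} and \eqref{EqnNondeg}, this gives $[\hg_{ab}^c]\lesssim h$.

\emph{The coefficient $\hat\beta=\beta_{jk}r_j^2/r_k$, with $r_k<r_j$.} Here we use pseudoconvexity. Let $z\in B$ and $\ell=r_kh^{-1/2}\leq h^{1/2}$. If $|\beta(z)|\lesssim\ell$, then $|\hat\beta(z)|\lesssim h^{3/2}$. So assume that $|\beta(z)|$ exceeds a large multiple of $\ell$. View $\beta$ as a vector in $\R^2$, take a unit vector $w$ with $w\cdot\beta(z)\ge|\beta(z)|/2$, and let $z(s)=e^{sW_k^w}z$. For $0\le s\le\ell$, \eqref{EqnJac1} gives
$$\frac d{ds}\lambda_j(z(s))\le C\lambda_j(z(s))-\frac14|\beta(z)|\lambda_k(z(s)).$$
Since $\lambda_j(z(\ell))\ge0$, we obtain
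$$\lambda_j(z)\gtrsim|\beta(z)|\int_0^\ell\lambda_k(z(s))\,ds.$$
The permitted vectors $w$ fill an arc of fixed length. By \eqref{EqnNondeg}, one of them has $|(W_k^w)^i\lambda_k(z)|r_k^i\gtrsim\delta/r_k^2$ for some $i\le m-2$. Expand $\lambda_k(z(s))$ to order $2N_0$, with error $O(\delta^4)$. Since $\lambda_k\geq0$ and $\ell\ge r_k$, the equivalence of norms on polynomials shows that the last integral is $\gtrsim\ell\delta/r_k^2$. Therefore
$$|\hat\beta(z)|\lesssim\hl_j(z)\,r_k/\ell\lesssim h^{1/2},$$
and $[\hat\beta]\lesssim h^{1/2}$ by \eqref{EqnSupJet}.

Finally, consider $\hl_j$. Call a letter \emph{foreign} if its color is not $j$. For foreign $a$ we have $[\hW_a\hl_j]\lesssim h^{1/2}$. This follows from \eqref{EqnJac1} and the bound on $\hat\beta$ if $a\neq0$, and from $\hW_0\hl_j=r_j^2T\lambda_j$ if $a=0$.

Interchanging two adjacent letters in $\hW^I\hl_j(x)$ produces shorter words. Each of these either has a coefficient $O(h^{1/2})$ or contains the foreign letter $0$. By induction on the length, letters may be permuted at a cost $O(h^{1/2})$, and every word containing a foreign letter gives $O(h^{1/2})$. Only symmetrized words of color $j$ remain. Those of length at most $m-2$ give at most an absolute constant $C_0$, by polarization and the definition of $\eps_j$. The longer ones give $O(h^{m+1}/\delta)=O(h^{1/2})$.
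\end{proof}

\section{The Basic Estimate}\label{SecBasic}
We use the semiclassical calculus with parameter $\delta$; see \cite{Zwo12}. Let $\tau(x,\xi)=\xi(T)$, and let $\sK$ be a compact subset of $\{\tau>0\}\subset T^*U$. All families below may depend on further parameters, and all estimates are uniform in them.

A family of forms is \emph{negligible} if it is $O(\delta^\infty)$ in every Sobolev space. A family $u$ is \emph{localized} in $\sK$ if $\|u\|_2=O(\delta^{-C})$ and $Bu$ is negligible for every semiclassical operator $B$ whose microsupport misses $\sK$. Localization is preserved by fixed differential operators, and by multiplication by polynomially bounded constants.

A \emph{cutoff} is a semiclassical operator $P$ with compact microsupport in $\{\tau>0\}$. Its kernel is
$$O\big(\delta^{-2n-1}(1+d(x,y)/\delta)^{-N}\big)$$
for every $N$, where $d$ is a Riemannian distance. By Lemma \ref{LemmaWeight}(a), cutoffs are uniformly bounded on $L^2(\varrho^N)$ for every $N\in\R$. A localized $u$ equals $Pu$ modulo a negligible family, for a suitable cutoff $P$. We may therefore treat it as supported in $U$.

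Let $t_1$ be the element of $2^\N\delta$ nearest to $\delta^{1/(4m)}$, and put
$$R_t=(1+itD)^{-1}.$$

\begin{lemma}\label{LemmaLocal}
If $f$ is localized in $\sK$ and $|t|\le t_1$, then so is $u=R_tf$.
\end{lemma}
\begin{proof}
The energy inequality bounds $e^{i\theta D}$ on each Sobolev space by $Ce^{C|\theta|}$. Hence $R_t=\int_0^\infty e^{-\theta}e^{-i\theta tD}d\theta$ is uniformly bounded there for small $t$, and all Sobolev norms of $u$ are polynomially bounded.

Let $B$ be a semiclassical operator of any order, with scalar principal symbol and with microsupport missing $\sK$. Then $[D,B]$ is a semiclassical operator of the same order, with no larger microsupport. From $Bu=R_t(Bf+it[D,B]u)$ we get
$$\|Bu\|_2\lesssim t_1\|B'u\|_2+O(\delta^\infty),$$
where $B'$ is of the same kind as $B$ and is elliptic on the microsupport of $B$. Iterating, $\|Bu\|_2=O(\delta^\infty)$.
\end{proof}

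\begin{prop}\label{PropBasic}
Let $\delta\le t\le t_1$ and $N\in\R$. Let $\varrho$ be a weight from Lemma \ref{LemmaWeight} whose second scale is at least $t$, and write $\|u\|_N=\|\varrho^{-N}u\|_2$. For localized $u$,
\begin{multline*}
\|u\|_N+t\sum_j\Big(\|\Lb_ju\|_N+\|L_j\iota_ju\|_N+\|\eps_j(\cdot,\delta)^{-1}\iota_ju\|_N\Big)\\
\lesssim\|(1\pm itD)u\|_N+O(\delta^\infty).
\end{multline*}
\end{prop}
\begin{proof}
Let $A$ be large and $e^{-\psi}=(A+\varrho)^{-2N}$. In this proof, unmarked norms and inner products are those of $L^2(e^{-\psi})$, and $r_j$ is the function $r_j(x;\delta,t)$. Constants are independent of $A$ unless they are written $C_A$. We omit the terms $O(\delta^\infty)$. By Lemma \ref{LemmaWeight}(a),
\begin{equation}\label{EqnPsi}
r^I|W^I\psi|\lesssim\kappa:=A^{-1/m}\qquad(|I|=1,2).
\end{equation}

\emph{Step 1: the field $T$.} We claim that for localized $v$,
\begin{equation}\label{EqnT}
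\begin{gathered}
\|\delta Tv\|\lesssim\|v\|,\qquad
|(\lambda_jTv,v)|\lesssim\delta^{-1}\|\lambda_j^{1/2}v\|^2+C_A\|v\|^2,\\
\delta^{-1}\|\lambda_j^{1/2}v\|^2\lesssim\operatorname{Re}(-i\lambda_jTv,v)+C_A\|v\|^2.
\end{gathered}
\end{equation}
Work in coordinates, with an orthonormal basis of forms. Let $\omega^2$ be the volume density times either $e^{-\psi}$ or $(\lambda_j+A\delta)e^{-\psi}$. We may extend $\omega$ to $\R^{2n+1}$ so that
$$\omega(x)/\omega(y)\le\big(1+C|x-y|/(A\delta)\big)^{|N|+1}.$$
For $g\in C_0^\infty(\R)$, the multiplier $g(-i\delta T)$ is a convolution along $T$ with a Schwartz function at scale $\delta$. Hence, for Lebesgue measure,
$$\|\omega g(-i\delta T)v-g(-i\delta T)(\omega v)\|_2\lesssim A^{-1}\|\omega v\|_2.$$
Choose $g\ge0$ supported in $(0,\infty)$ and equal to $1$ near $\tau(\sK)$, so that $g(-i\delta T)v=v$ modulo negligible terms. Apply the last inequality to $g(\tau)$ and to $\tau g(\tau)\gtrsim g(\tau)$. For $A$ large, we get
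$$\|\omega\,\delta Tv\|_2\lesssim\|\omega v\|_2,\qquad
\operatorname{Re}\int\omega^2\langle-i\delta Tv,v\rangle\gtrsim\|\omega v\|_2^2.$$
The two choices of $\omega$ give \eqref{EqnT}.

\emph{Step 2: integration by parts.} Let $L_j^\psi=L_j-L_j\psi+O(1)$ be minus the adjoint of $\Lb_j$ in $L^2(e^{-\psi})$. Then
\begin{equation}\label{EqnComm}
[L_j^\psi,\Lb_k]=[L_j,\Lb_k]^T+\psi_{j\bar k}+\sum_l\big(O(1)L_l^\psi+O(1)\Lb_l\big)+O(1).
\end{equation}
Here the first term is the part of the bracket along $T$, the $O(1)$ are fixed smooth functions, and
$$\psi_{j\bar k}=\Lb_kL_j\psi+[L_j,\Lb_k]^{1,0}\psi.$$
This holds in any frame, and the first two terms of \eqref{EqnComm} are tensorial in $L_j,\Lb_k$. In the diagonalizing frame, \eqref{EqnPsi} and \eqref{EqnJetsCap} give $|\psi_{j\bar k}|\lesssim\kappa/(r_jr_k)$.

For an orthonormal frame, the relations $e_j\iota_k+\iota_ke_j=\delta_{jk}$ yield the standard identity
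$$\Big\|\sum_je_j\Lb_ju\Big\|^2+\Big\|\sum_j\iota_jL_j^\psi u\Big\|^2
=\sum_j\|\Lb_ju\|^2+\sum_{j,k}\big([L_j^\psi,\Lb_k]\iota_ju,\iota_ku\big).$$
Let $D_\psi$ be the sum of $\db$ and its adjoint in $L^2(e^{-\psi})$. Since $\db^2=0$, the left side is at most $2\|D_\psi u\|^2+C\|u\|^2$. On the right, insert \eqref{EqnComm} and integrate the $L_l^\psi$ by parts. The last two terms of \eqref{EqnComm} contribute $O(\|u\|^2+\|u\|\sum\|\Lb_lu\|)$. The first two may be rewritten in the diagonalizing frame, with error $O(\|u\|^2)$. By \eqref{EqnT},
\begin{equation}\label{EqnMK}
\sum_j\Big(\|\Lb_ju\|^2+\delta^{-1}\|\lambda_j^{1/2}\iota_ju\|^2\Big)
\lesssim\|D_\psi u\|^2+\kappa\sum_j\|r_j^{-1}\iota_ju\|^2+C_A\|u\|^2.
\end{equation}
In the same way, the identity $\|L_j^\psi v\|^2=\|\Lb_jv\|^2+([L_j^\psi,\Lb_j]v,v)$ gives
\begin{equation}\label{EqnLj}
\|L_jv\|^2\lesssim\sum_l\|\Lb_lv\|^2+\delta^{-1}\|\lambda_j^{1/2}v\|^2+\kappa\|r_j^{-1}v\|^2+C_A\|v\|^2.
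\end{equation}

\emph{Step 3: the uncertainty principle.} We claim that
\begin{equation}\label{EqnUncert}
\|r_j^{-1}v\|^2\lesssim\|L_jv\|^2+\|\Lb_jv\|^2+\delta^{-1}\|\lambda_j^{1/2}v\|^2+t^{-2}\|v\|^2.
\end{equation}
It suffices to consider points $x$ where $\eps=\eps_j(x,\delta)\le t$. Put $x_w=e^{W_j^w}x$ for $|w|\le\sigma'\eps$, with $\sigma'$ a small constant. By Corollary \ref{CorChart} and \eqref{EqnPsi}, both $\eps_j$ and $e^{-\psi}$ vary by bounded factors on this disc. The function $\lambda_j(x_w)$ is $\lesssim\delta/\eps^2$ there. Its average is $\gtrsim\delta/\eps^2$, by Taylor's theorem, the definition of $\eps_j$, and the bound $\eps^m\lesssim\delta$. Multiply
$$|v(x)|^2\lesssim|v(x_w)|^2+\eps^2\int_0^1\big(|L_jv|^2+|\Lb_jv|^2\big)(x_{\theta w})\,d\theta$$
by $\delta^{-1}\lambda_j(x_w)$ and average over $w$. Then integrate against $e^{-\psi(x)}$. For fixed $w$ and $\theta$, the substitution $x\mapsto x_{\theta w}$ has Jacobian $\approx1$. This gives \eqref{EqnUncert}.

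\emph{Step 4.} Let
$$E^2=\sum_j\big(\|\Lb_ju\|^2+\|L_j\iota_ju\|^2+\|r_j^{-1}\iota_ju\|^2\big).$$
Combining \eqref{EqnMK} with \eqref{EqnLj} and \eqref{EqnUncert} for $v=\iota_ju$, we find
$$t^2E^2\lesssim t^2\|D_\psi u\|^2+\kappa t^2E^2+(1+C_At^2)\|u\|^2.$$
Now $D_\psi$ is symmetric, and $D_\psi-D=\sum_j(L_j\psi)\iota_j$. Hence
$$\|u\|^2+t^2\|D_\psi u\|^2=\|(1\pm itD_\psi)u\|^2\lesssim\|(1\pm itD)u\|^2+\kappa^2t^2E^2.$$
Choose $A$ large, and then $\delta$ so small that $C_At_1^2\le1$. The terms with $\kappa$ are absorbed, and the proposition follows.
\end{proof}

\begin{rmk}\label{RmkSym}
Our arguments use only \eqref{EqnD}, the anticommutation relations, and $\db^2=0$. These are symmetric under
$$(\db,\,e_j,\,\Lb_j,\,T)\longleftrightarrow(\db^*,\,-\iota_j,\,L_j,\,-T).$$
Every statement on $\{\tau>0\}$ thus has a mirror image on $\{\tau<0\}$, with degree $q$ replaced by $n-q$.
\end{rmk}

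\subsection{The $L^2$ Theory}\label{SecL2}
The operator $D$ is elliptic except on the annihilator of $T^{1,0}M\oplus T^{0,1}M$. Choose a finite partition
$$I=B_0+\sum_\alpha B_\alpha$$
into classical operators of order zero, which preserve degrees and have scalar principal symbols. We arrange that $D$ is elliptic on the microsupport of $B_0$, and that each $B_\alpha$ is microsupported in a cone $\{\pm\tau\gtrsim|\xi|\}$ over a compact subset of some $U$.

Let $I=\sum_\delta\Delta_\delta$, $\delta=1,\frac12,\frac14,\ldots$, be a Littlewood-Paley decomposition by functions of a connection Laplacian. Let $\widetilde\Delta_\delta$ be of the same kind, with $\widetilde\Delta_\delta\Delta_\delta=\Delta_\delta$. Then $B_\alpha\Delta_\delta$ and $B_\alpha\widetilde\Delta_\delta$ are cutoffs, or mirror images of cutoffs.

\begin{cor}\label{CorL2}
$D$ has closed range, and $G:L^2_s\to L^2_{s+\frac1m}$ for every $s\in\R$.
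\end{cor}
\begin{proof}
Let $u$ have degree $q$, with $1\le q\le n-1$, and let $v=B_\alpha\Delta_\delta u$. Proposition \ref{PropBasic}, with $N=0$ and $t=t_1$, or its mirror image, gives
$$\delta^{-1/m}\|v\|_2\lesssim\|Dv\|_2+t_1^{-1}\|v\|_2+O(\delta^\infty)\|u\|_2.$$
Absorb the middle term, square, and sum over $\delta$. The commutators $[D,B_\alpha\Delta_\delta]$ are bounded and almost orthogonal, and $B_0u$ is controlled by ellipticity. We obtain the subelliptic estimate
$$\|u\|_{L^2_{1/m}}\lesssim\|Du\|_2+\|u\|_2.$$

By the theory of Kohn and Nirenberg \cite{KN65}, such an estimate has the following consequences in degree $q$. The operator $\Box_b$ has compact resolvent and smooth kernel, and its relative inverse $K_q$ satisfies $DK_q:L^2_s\to L^2_{s+1/m}$ for all real $s$.

The nonzero spectra of $\Box_b$ in degrees $0$ and $n$ are contained in those in degrees $1$ and $n-1$, so $D$ has closed range. Since $n\ge2$, each component of $G$ is a component of some $DK_q$ with $1\le q\le n-1$, or the adjoint of one. This completes the proof.
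\end{proof}

\section{Elementary Operators}\label{SecElem}
Fix a point $x_0$ and scales $\delta\le t'\le t\le t_1$. Weights will be taken at scale $t$, and derivatives at scale $t'$. Thus $\varrho$ is the weight attached to $(x_0,\delta,t)$, while
$$\eps=\eps(x_0,\delta),\qquad r=r(x_0;\delta,t')$$
are constants. Put
$$\hW_a=r_aW_a,\qquad\|u\|_{k,N}=\sum_{|I|\le k}\|\hW^Iu\|_N.$$
The $\iota_j$ are contractions with the members of a frame of $T^{0,1}M$. We use the dual basis of forms, in which they are constant matrices. We call the operators
$$Y=\Lb_j,\qquad Y=L_j\iota_j,\qquad Y=\delta^{-1/m}\iota_j$$
\emph{admissible}. They are understood to carry a factor in $C_0^\infty(U)$ that equals $1$ on the region under study.

\begin{prop}\label{PropSmooth}
Given $k$ and $J$, there is a $C$ with the following property. Let $N\ge C$ and $t'\le t''\le t$, let $Y$ be admissible, and let $f$ be localized with $\|f\|_2\lesssim1$. Then
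$$\|R_{\pm t''}f\|_{k+1,N}+t''\|YR_{\pm t''}f\|_{k,N}\lesssim\|f\|_{k,N-C}+\delta^J.$$
\end{prop}
\begin{proof}
We omit the terms $O(\delta^\infty)$. The constant $C$ may change from line to line, but does not depend on $N$.

Call a function $g$ \emph{tempered} if $|\hW^Ig|\lesssim\varrho^{C_I}$ for all $I$. Let $\sX$ be the class of vector fields
$$g\,\delta T+\delta^\nu\sum_cg_c\hW_c$$
with $g$ and the $g_c$ tempered. By Lemma \ref{LemmaWeight}(b), the estimates \eqref{EqnJets} and \eqref{EqnJetsCap} hold at every point with the radii of $x_0$, at the cost of powers of $\varrho$. Hence
\begin{equation}\label{EqnX}
[\hW_a,\eps_bW_b]\in\sX,\qquad[\hW_a,\hW_b]\in\sX,\qquad[\hW_a,\sX]\subset\sX.
\end{equation}

Let $V_j=r_j\Lb_j$, and let $v$ be localized. By \eqref{EqnT}, $\|\delta Tv\|_N\lesssim\|v\|_N$. Integrate by parts in $\|r_jL_jv\|_N^2$, and use \eqref{EqnX} and the fact that $\varrho$ is tempered. This gives
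$$\|r_jL_jv\|_N^2\lesssim\|V_jv\|_N^2+\|v\|_{1,N}\|v\|_{N-C}.$$
Therefore $\|v\|_{1,N}\lesssim\sum_j\|V_jv\|_N+\|v\|_{N-C}$. Commuting each $V_j$ to the right and using induction, we obtain
\begin{equation}\label{EqnEll}
\|v\|_{k,N}\lesssim\sum_{|I|\le k}\|V^Iv\|_{N-C}.
\end{equation}
For $X\in\sX$, we also obtain
\begin{equation}\label{EqnXBound}
\|Xv\|_N\lesssim\|v\|_{N-C}+\delta^\nu\sum_j\|V_jv\|_{N-C}.
\end{equation}

Next we compute commutators. Consider operators $\sD=\sum_l\mathsf E_l\Lb_l+\mathsf E_0$ with uniformly smooth matrix coefficients. Since $T^{0,1}M$ is integrable, this class is preserved by commutation with $V_j$. By this fact and \eqref{EqnX},
\begin{equation}\label{EqnCommV}
[V^I,\sD]=\sum_{|I'|<|I|}\sD_{I'}V^{I'},\qquad
[V^I,L_j\iota_j]=\sum_{|I'|<|I|}X_{I'}\,\eps_j^{-1}\iota_jV^{I'}.
\end{equation}
Here the $\sD_{I'}$ are in the same class as $\sD$, and $X_{I'}\in\sX$. By \eqref{EqnD}, we have $D=\sD-\sum_jL_j\iota_j$ for such a $\sD$.

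Let $u=R_{\pm t''}f$, which is localized by Lemma \ref{LemmaLocal}. Define
$$\sE_k(N)=\sum_{|I|\le k}\Big\{\|V^Iu\|_N+t''\sum_j\big(\|\Lb_jV^Iu\|_N+\|L_j\iota_jV^Iu\|_N+\eps_j^{-1}\|\iota_jV^Iu\|_N\big)\Big\},$$
and $\sE_{-1}=0$. Apply Proposition \ref{PropBasic} to $V^Iu$, which satisfies
$$(1\pm it''D)V^Iu=V^If\mp it''[V^I,D]u.$$
Lemma \ref{LemmaWeight}(b), \eqref{EqnCommV}, and \eqref{EqnXBound} give
$$\sE_k(N)\lesssim\|f\|_{k,N-C}+\sE_{k-1}(N-C)+\delta^\nu\sE_k(N-C).$$
Localization gives the crude bound $\sE_k(N)\lesssim\delta^{-k-1}$ for $N\ge0$. Iterate the last inequality more than $(J+k+1)/\nu$ times, and induct on $k$. For $N\geq C$, this yields
$$\sE_k(N)\lesssim\|f\|_{k,N-C}+\delta^J.$$

Since $r_j\le t''$, we have $\sum_{|I|\le k+1}\|V^Iu\|_N\lesssim\sE_k(N)$. By \eqref{EqnCommV}, \eqref{EqnXBound}, and $\eps_j\lesssim\delta^{1/m}$, we have $t''\|V^IYu\|_N\lesssim\sE_k(N-C)$ for $|I|\le k$. The proposition now follows from \eqref{EqnEll}.
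\end{proof}

Fix an integer $\ell\ge n+2$, and define
$$S_t=(1+t^2D^2)^{-\ell}=(R_tR_{-t})^\ell.$$
Our elementary operators are the $A(S_t-S_{2t})P$, with $A$ as in the next corollary. The corollary also covers their sums over consecutive values of $t$.

\begin{cor}\label{CorElem}
Let $P$ be a cutoff and $Y$ admissible. Let $A$ be one of $YG$, $GY^*$, $t^{-1}G$, and let $F=A(S_{t'}-S_t)Pf$. With $B=B(x_0,\sigma_0r(x_0;\delta,t))$,
$$\sum_{|I|\le n+2}\|\hW^IF\|_{L^2(B)}\lesssim|B|^{1/2}\sM_2f(x_0).$$
The same holds for $F=A(I-S_\delta)Pf$, with $t'=t=\delta$. In all cases $F$ is localized, if $\|f\|_2=1$.
\end{cor}
\begin{proof}
Normalize $\|f\|_2=1$. Let $U_t=R_tR_{-t}$. We have
$$U_{t'}-U_t=(t^2-t'^2)D^2U_{t'}U_t,\qquad tDR_{-t}=i(I-R_{-t}).$$
Hence
\begin{equation}\label{EqnFactor}
G(S_{t'}-S_t)=tR_t\,\Xi=\Xi\,tR_t,
\end{equation}
where
$$\Xi=i\Big(1-\frac{t'^2}{t^2}\Big)(I-R_{-t})\sum_{\mu=0}^{\ell-1}U_{t'}^{\mu+1}U_t^{\ell-1-\mu}.$$
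Each term of $\Xi$ contains at least $2\ell$ resolvents. By Lemma \ref{LemmaLocal}, $F$ is localized. For $A=YG$ or $t^{-1}G$, repeated use of Proposition \ref{PropSmooth} gives, for large $N$,
\begin{equation}\label{EqnElemW}
\|F\|_{n+2,N}\lesssim\|f\|_{N-C}+\delta^{n+1}.
\end{equation}

For $A=GY^*$, we write $F=\Xi\,(tR_tY^*Pf)$. Choose a cutoff $P'$ equal to the identity near the microsupport of $P$. Then $tR_tY^*P$ agrees with $P'^*tR_tY^*P$ up to a negligible operator. The adjoint of the latter is $P^*(tYR_{-t})P'$, which is bounded for every weight $\varrho^N$ by Proposition \ref{PropBasic}. By duality, $tR_tY^*P$ is bounded for every such weight. So \eqref{EqnElemW} holds in this case as well.

For $I-S_\delta$, use \eqref{EqnFactor} with $0$ in place of $t'$. This gives \eqref{EqnElemW} without derivatives. The derivatives are then free: all the radii equal $\delta$, and $\delta^{|I|}W^IP'$ is a cutoff.

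Finally, apply Lemma \ref{LemmaWeight}(c) to \eqref{EqnElemW}, noting that $\delta^{n+1}\lesssim|B|^{1/2}$ and $\sM_2f\ge1$.
\end{proof}

\section{$L^p$ Boundedness}\label{SecLp}
Let $\pi_0$ be the projection onto forms of degree zero. On $U$, we have $I-\pi_0=\sum_j\mathsf E_j\iota_j$ with smooth matrices $\mathsf E_j$. An odd function $G'$ of $D$ satisfies $\pi_0G'\pi_0=0$. Hence, for forms supported in $U$, we have on $U$
\begin{equation}\label{EqnSplit}
G'=\sum_j\mathsf E_j\iota_jG'+\sum_j\pi_0G'\iota_j^*\mathsf E_j^*.
\end{equation}
This reduces estimates for $\delta^{-1/m}G$ to estimates for $YG$ and $GY^*$, with $Y=\delta^{-1/m}\iota_j$.

\begin{prop}\label{PropBilinear}
Let $P$ be a cutoff, let $Y$ be admissible, and let $A=YG$ or $GY^*$. Then
\begin{gather}
|G(I-S_{t_1})Pf|\lesssim\delta^{1/m}\sM_2f,\label{EqnPointwise}\\
\int|A(I-S_{t_1})Pf|\,|g|\lesssim\int\sM_2f\,\sM g.\label{EqnBilinear}
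\end{gather}
\end{prop}
\begin{proof}
Away from the projection to $M$ of the microsupport of $P$, the left sides are negligible. They are then controlled by the term $\|\cdot\|_{L^1}$ in $\sM$. So we may work in $U$. All scales $t$ below belong to $2^\N\delta$.

Corollary \ref{CorElem}, Corollary \ref{CorChart}(a), and the Sobolev embedding theorem give
$$|G(I-S_\delta)Pf|\lesssim\delta\,\sM_2f,\qquad|G(S_t-S_{2t})Pf|\lesssim t\,\sM_2f.$$
Sum these for $t<t_2$, where $t_2\approx\delta^{1/m}$. For the remaining term $G(S_{t_2}-S_{t_1})Pf$, use \eqref{EqnSplit} and Corollary \ref{CorElem} with $t'=t_2$ and $t=t_1$. Here both sets of radii are comparable to $\eps$, so the Sobolev embedding gives the bound $\delta^{1/m}\sM_2f$. This proves \eqref{EqnPointwise}.

For \eqref{EqnBilinear}, write $F_{[t',t]}=A(S_{t'}-S_t)Pf$. As above, $|A(I-S_\delta)Pf|\lesssim\sM_2f$, so it remains to treat $F_{[\delta,t_1]}$. Given $x_0$, choose $\rho_j\in2^\N\delta$ with $\rho_j\le\eps_j(x_0,\delta)<2\rho_j$. The balls $B(x_0,\sigma\rho)$ contain a cover of bounded overlap. It therefore suffices to prove \eqref{EqnBilinear} with both integrals taken over one such ball.

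Relabel the colors so that
$$\delta=\rho_0\le\rho_1\le\cdots\le\rho_n\le\rho_{n+1}:=t_1.$$
Then $F_{[\delta,t_1]}=\sum_{l=0}^nF^l$, where $F^l=F_{[\rho_l,\rho_{l+1}]}$. For $l=n$, both sets of radii are again comparable to $\eps$, and $|F^n|\lesssim\sM_2f$.

Fix $l<n$. In the chart $\Phi_{x_0}$, write $y=(y',y'')$, where $y'$ consists of the variables of colors $0,\ldots,l$. Cut the range of $y''$ into cubes $Q_0$ of half-side $\sigma\rho_{l+1}$. Subdivide each of them dyadically, down to the \emph{minimal} cubes of half-side $\sigma\rho_l$. For a cube $Q$ of half-side $\sigma t$, let $\hQ$ be the product of $Q$ with the full range of $y'$, and put
$$m_Q=\inf_{\hQ}\sM_2f.$$
The rectangle $\hQ$ has half-sides $\sigma\min\{t,\rho_a\}$. By Corollary \ref{CorChart}(c), for each $z\in\hQ$ it lies in $B(z,\sigma_0r(z;\delta,t))$ and has comparable volume. In particular,
\begin{equation}\label{EqnAvg}
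\int_{\hQ}|g|\lesssim|\hQ|\inf_{\hQ}\sM g.
\end{equation}

Define a step function $\phi$ on $Q_0$ by $\phi=\sup_{\widehat{Q'}}|F^l|$ on each minimal cube $Q'$. For $Q$ of half-side $\sigma t$ and center $y''_Q$, put
$$c_Q=\sup_{y'}\big|F_{[t,\rho_{l+1}]}(y',y_Q'')\big|,$$
so that $c_{Q_0}=0$. We claim that
\begin{equation}\label{EqnOsc}
\frac1{|Q|}\int_Q|\phi-c_Q|\le C\,m_Q.
\end{equation}
Split $F^l=F_{[\rho_l,t]}+F_{[t,\rho_{l+1}]}$. For the first term, apply the Sobolev embedding on each minimal rectangle in $\hQ$, and add. By Corollary \ref{CorChart}(c), the mean square of the suprema is
$$\lesssim|\hQ|^{-1}\sum_{|I|\le n+2}\|\hW^IF_{[\rho_l,t]}\|^2_{L^2(\hQ)},$$
with derivatives at scale $t'=\rho_l$. This is $\lesssim m_Q^2$, by Corollary \ref{CorElem} centered at an arbitrary point of $\hQ$.

The second term is the sum of the $F_{[t'',2t'']}$ over $t\le t''<\rho_{l+1}$. Apply Corollary \ref{CorElem} and the Sobolev embedding on the rectangle over the ancestor of $Q$ of half-side $\sigma t''$. This gives
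$$|\nabla_{y''}F_{[t'',2t'']}|\lesssim m_Q/t''\quad\text{on }\hQ.$$
For each fixed $y'$, the second term thus varies by $O(\sum_{t''\geq t}m_Q\,t/t'')=O(m_Q)$ over $Q$. This proves \eqref{EqnOsc}.

We now use a stopping time. Start from $Q_0$. Inside a selected cube $Q$, select the maximal subcubes $Q'$ on which the average of $|\phi-c_Q|$ exceeds $2Cm_Q$. They occupy at most half of $Q$. Outside them, $|\phi-c_Q|\le2Cm_Q$. By maximality and \eqref{EqnOsc}, $|c_{Q'}-c_Q|\lesssim m_Q+m_{Q'}$. Therefore
$$\phi\lesssim\sum_{Q\text{ selected}}m_Q1_Q.$$
Each selected cube has a subset of at least half its measure, and these subsets are disjoint. By \eqref{EqnAvg},
$$\int_{\widehat{Q_0}}|F^l||g|\lesssim\sum_{Q\text{ selected}}|\hQ|\,m_Q\inf_{\hQ}\sM g\lesssim\int_{\widehat{Q_0}}\sM_2f\,\sM g.$$
Summing over $Q_0$ and $l$ completes the proof.
\end{proof}

\begin{cor}\label{CorVector}
Let $P,P'$ be cutoffs, and let $A$ be one of $YG$, $GY^*$, $\delta^{-1/m}G$. Set
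$$A_\delta=P'A(I-S_{t_1})P.$$
Then $(f_\delta)\mapsto(A_\delta f_\delta)$ is bounded on $L^p(\ell^2)$ for $1<p<\infty$.
\end{cor}
\begin{proof}
By \eqref{EqnSplit}, it suffices to treat $A=YG$ and $A=GY^*$. The cutoff $P'$ is dominated by the Hardy-Littlewood maximal function. If $2<p,q<\infty$, then \eqref{EqnFS} shows that $\sM_2$ is bounded on $L^p(\ell^q)$ and $\sM$ on $L^{p'}(\ell^{q'})$. Summing \eqref{EqnBilinear} over $\delta$, we get boundedness on $L^p(\ell^q)$ in this range.

The adjoints $A_\delta^*$ have the same form, so boundedness also holds for $1<p,q<2$. The convex hull of the open squares $(0,\frac12)^2$ and $(\frac12,1)^2$ contains $(\frac1p,\frac12)$ for every $1<p<\infty$. Complex interpolation finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ThmGain} and \ref{ThmRiesz}]
We use the partition of Section \ref{SecL2}. By Corollary \ref{CorL2}, both $G$ and $\Pi=I-DG$ are continuous on smooth forms and on distributions.

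By microlocal ellipticity, $B_0=DE$ and $E=DE'$ modulo smoothing operators, where $E$ is a classical operator of order $-1$. Hence $GB_0=E$ modulo a smoothing operator. All the assertions therefore hold with $GB_0$ in place of $G$.

Consider $GB_\alpha$. By Remark \ref{RmkSym}, we may assume that $B_\alpha$ is microsupported in $\{\tau>0\}$. Put $P=B_\alpha\widetilde\Delta_\delta$. Finitely many values of $\delta$ contribute a smoothing operator, and we discard them. Then
\begin{equation}\label{EqnFinal}
GB_\alpha f=\sum_\delta G(I-S_{t_1})P\Delta_\delta f+\sum_\delta GS_{t_1}P\Delta_\delta f.
\end{equation}

For the second sum, write
$$GS_{t_1}=t_1^{-2\ell}\,G^\ell\,\big[t_1^2D^2(1+t_1^2D^2)^{-1}\big]^\ell\,G^{\ell+1}.$$
By Corollary \ref{CorL2}, $\|G^{\ell+1}P\|_{L^2\to L^2}\lesssim\delta^{\ell/m}$. Since $t_1^{-2\ell}\approx\delta^{-\ell/(2m)}$, it follows that
$$\|GS_{t_1}P\|_{L^2\to L^2_{\ell/m}}\lesssim\delta^{\ell/(2m)}.$$
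Given $s$ and $J$, we choose $\ell$ so large that the second sum in \eqref{EqnFinal} maps $L^p_s$ and $\Lambda_s$ into $C^J$.

The terms of the first sum are localized, by Corollary \ref{CorElem}. Up to negligible operators, we may therefore insert on their left any number of cutoffs equal to the identity near the microsupport of $P$. The same is true after applying an admissible $Y$. We use the standard Littlewood-Paley inequalities (see \cite{SS89}): for a cutoff $P''$,
\begin{gather*}
\Big\|\Big(\sum_\delta\delta^{-2s}|\Delta_\delta f|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_{L^p_s},\\
\Big\|\sum_\delta P''g_\delta\Big\|_{L^p_s}\lesssim\Big\|\Big(\sum_\delta\delta^{-2s}|g_\delta|^2\Big)^{1/2}\Big\|_p.
\end{gather*}
Analogous inequalities hold for $\Lambda_s$, with the norm $\sup_\delta\delta^{-s}\|\cdot\|_\infty$.

Corollary \ref{CorVector} with $A=\delta^{-1/m}G$ now gives $GB_\alpha:L^p_s\to L^p_{s+1/m}$. Since $\|\sM_2f\|_\infty\lesssim\|f\|_\infty$, the estimate \eqref{EqnPointwise} gives $GB_\alpha:\Lambda_s\to\Lambda_{s+1/m}$. This proves Theorem \ref{ThmGain}.

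For Theorem \ref{ThmRiesz}, choose the partition so that each $B_\alpha$ either lies over the given set $U$, or lies over a set disjoint from the support of $\chi$. In the second case, the first sum in \eqref{EqnFinal} is smooth near the support of $\chi$, and there is nothing to prove. In the first case, $e_j\Lb_j$ and $\iota_jL_j$ are smooth matrix multiples of admissible operators, up to terms of order zero. This is also true for the mirror image, whose admissible operators include $L_j$ and $\Lb_je_j$. So Corollary \ref{CorVector} with $A=YG$ gives the boundedness of $\chi e_j\Lb_jG$ and $\chi\iota_jL_jG$.

By \eqref{EqnD} and a partition of unity, $\db G$ and $\db^*G$ are bounded on $L^p_s$, and hence so is $\Pi=I-DG$. The final inequality follows from $\db\db^*=\db G\,\Box_b$ and $\db^*\db=\db^*G\,\Box_b$.
\end{proof}

\section{Closing Remarks}
The balls in \cite{Str08} are generated by two commuting families of vector fields together. Ours are intersections. The ball at scale $\delta$ has radii $\eps_j(x,\delta)$, and the resolvent cuts these down to $t$. Finite propagation speed alone would confine the resolvent only to distances of order $t$. The confinement to the smaller radii $\eps_j$ comes from Proposition \ref{PropBasic}, and rests on the fact that a weight changes $\db^*$ but not $\db$.

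We have not shown that the Hodge projections preserve $\Lambda_s$; the sum over $t$ in \eqref{EqnBilinear} uses cancellation, and our argument for it requires $1<p<\infty$. Nor have we described an intrinsic algebra containing these operators, in the manner of \cite{Str08}. The pointwise kernel bounds and the full list of second-order estimates that Nagel and Stein obtain on their models are not addressed here either.

Finally, one should not expect finite type alone to replace our hypothesis. Du \cite{Du26} has found pseudoconvex domains of finite type in $\mathbb C^3$ on which the interior equation $\bar\partial u=f$ has no bounded solution for some bounded closed $f$. In our argument, diagonalizability supplies Proposition \ref{PropGeom}, the inequality \eqref{EqnUncert}, and a fixed frame along which the maximal function factors.

\begin{thebibliography}{FKM90}
\bibitem[BC00]{BC00} B. Berndtsson and Ph. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. 235 (2000), 1--10.
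\bibitem[BS91]{BS91} H. P. Boas and E. J. Straube, \emph{Sobolev estimates for the $\bar\partial$-Neumann operator on domains in $\mathbb C^n$ admitting a defining function that is plurisubharmonic on the boundary}, Math. Z. 206 (1991), 81--88.
\bibitem[CD06a]{CD06a} Ph. Charpentier and Y. Dupain, \emph{Geometry of pseudo-convex domains of finite type with locally diagonalizable Levi form and Bergman kernel}, J. Math. Pures Appl. 85 (2006), 71--118.
\bibitem[CD06b]{CD06b} Ph. Charpentier and Y. Dupain, \emph{Estimates for the Bergman and Szeg\H{o} projections for pseudoconvex domains of finite type with locally diagonalizable Levi form}, Publ. Mat. 50 (2006), 413--446.
\bibitem[Chr88]{Chr88} M. Christ, \emph{Regularity properties of the $\bar\partial_b$ equation on weakly pseudoconvex CR manifolds of dimension 3}, J. Amer. Math. Soc. 1 (1988), 587--646.
\bibitem[Der78]{Der78} M. Derridj, \emph{R\'egularit\'e pour $\bar\partial$ dans quelques domaines faiblement pseudo-convexes}, J. Differential Geom. 13 (1978), 559--576.
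\bibitem[Du26]{Du26} Y.-H. Du, \emph{Failure of bounded $\bar\partial$-solvability on pseudoconvex domains of finite type}, arXiv:2611.03127.
\bibitem[Fef83]{Fef83} C. Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. 9 (1983), 129--206.
\bibitem[FK88]{FK88} C. Fefferman and J. J. Kohn, \emph{H\"older estimates on domains of complex dimension two and on three-dimensional CR manifolds}, Adv. Math. 69 (1988), 223--303.
\bibitem[FKM90]{FKM90} C. Fefferman, J. J. Kohn, and M. Machedon, \emph{H\"older estimates on CR manifolds with a diagonalizable Levi form}, Adv. Math. 84 (1990), 1--90.
\bibitem[FS71]{FS71} C. Fefferman and E. M. Stein, \emph{Some maximal inequalities}, Amer. J. Math. 93 (1971), 107--115.
\bibitem[FS74]{FS74} G. B. Folland and E. M. Stein, \emph{Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. 27 (1974), 429--522.
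\bibitem[Koe02]{Koe02} K. D. Koenig, \emph{On maximal Sobolev and H\"older estimates for the tangential Cauchy-Riemann operator and boundary Laplacian}, Amer. J. Math. 124 (2002), 129--197.
\bibitem[KN65]{KN65} J. J. Kohn and L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. 18 (1965), 443--492.
\bibitem[Ler10]{Ler10} A. K. Lerner, \emph{A pointwise estimate for the local sharp maximal function with applications to singular integrals}, Bull. Lond. Math. Soc. 42 (2010), 843--856.
\bibitem[Mac88]{Mac88} M. Machedon, \emph{Estimates for the parametrix of the Kohn Laplacian on certain domains}, Invent. Math. 91 (1988), 339--364.
\bibitem[NS06]{NS06} A. Nagel and E. M. Stein, \emph{The $\bar\partial_b$-complex on decoupled boundaries in $\mathbb C^n$}, Ann. of Math. 164 (2006), 649--713.
\bibitem[NSW85]{NSW85} A. Nagel, E. M. Stein, and S. Wainger, \emph{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985), 103--147.
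\bibitem[RS76]{RS76} L. P. Rothschild and E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976), 247--320.
\bibitem[SS89]{SS89} A. Seeger and C. D. Sogge, \emph{On the boundedness of functions of (pseudo-) differential operators on compact manifolds}, Duke Math. J. 59 (1989), 709--736.
\bibitem[Str08]{Str08} B. Street, \emph{An algebra containing the two-sided convolution operators}, Adv. Math. 219 (2008), 251--315.
\bibitem[Str11]{Str11} B. Street, \emph{Multi-parameter Carnot-Carath\'eodory balls and the theorem of Frobenius}, Rev. Mat. Iberoam. 27 (2011), 645--732.
\bibitem[Zwo12]{Zwo12} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
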